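\documentclass[10pt,letterpaper]{article}
\usepackage[scale=0.7]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newcommand{\CE}{Chv\'atal--Erd\H{o}s}

\title{A near-linear \CE\ condition\\ for spanning linkages in digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha(D)$ be the largest number of pairwise nonadjacent vertices of a digraph $D$. We prove that if $\alpha(D)\le a$ and $D$ is $C(a+r)\log^{13}(a+r)$-connected, then any $r$ disjoint ordered pairs of vertices can be joined by disjoint directed paths that together cover $D$. Up to the logarithmic factor, this is best possible for all $a$ and $r$. We also prove a robust Gallai--Milgram theorem: every $n$-vertex digraph $D$ has a set of $O(\alpha(D)\log^7 3n)$ vertices such that all induced subdigraphs containing this set have path covers with the same initial vertices and the same terminal vertices.
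\end{abstract}

\section{Introduction}

Chv\'atal and Erd\H{o}s~\cite{CE} proved that a graph on at least three vertices is Hamiltonian once its connectivity reaches its independence number. These two parameters also control spanning linkages. Ai and Shi~\cite[Theorem~1.2]{AS} showed that in a $6000(a+r)$-connected graph with independence number at most $a$, any $r$ disjoint pairs of vertices can be joined by disjoint paths covering the graph. We extend this to all digraphs, at the cost of a polylogarithmic factor.

Our digraphs are finite, with no loops or parallel arcs, and $2$-cycles are allowed. A digraph is $k$-connected if it has more than $k$ vertices and stays strongly connected after the deletion of any fewer than $k$ of them. A vertex set is \emph{stable} if it spans no arc, and $\alpha(D)$, often written $\alpha_0(D)$, is the largest size of a stable set. The largest size of a set spanning no $2$-cycle is denoted by $\alpha_2(D)$. Thus $\alpha(D)\le\alpha_2(D)$, and a tournament of order $n$ has $\alpha=1$ and $\alpha_2=n$.

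Earlier directed versions of the \CE\ theorem use the stronger hypothesis $\alpha_2(D)\le a$. Under it, Jackson~\cite{Jackson} showed that connectivity $2^a(a+2)!$ forces a Hamilton cycle, and Jackson and Ordaz~\cite{JO} conjectured that $a+1$ is enough. Ai and Shi~\cite{AS} obtained $12000a^2$, and Li and Ning~\cite{LN} obtained $O(a\log^4a/(\log\log a)^2)$. K\"uhn and Osthus~\cite[Question~9]{KO} record the question of whether any bound exists under the hypothesis $\alpha(D)\le a$.

Prescribing the ends of several paths is a further difficulty in digraphs. Thomassen~\cite{Thomassen} showed that no amount of connectivity guarantees even two disjoint paths with prescribed ends. In tournaments, Pokrovskiy~\cite{Pokrovskiy} proved that connectivity $452r$ suffices for $r$ paths, which are not required to cover all vertices. Our main result treats covering and linking together, and the two costs add.

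\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $a,r\ge1$, and let $D$ be a digraph with $\alpha(D)\le a$ and connectivity at least $C(a+r)\log^{13}(a+r)$. For any $2r$ distinct vertices $x_1,y_1,\dots,x_r,y_r$, there are disjoint directed paths $P_1,\dots,P_r$ covering $V(D)$ such that $P_i$ runs from $x_i$ to $y_i$ for every $i$.
\end{theorem}

Connectivity of order $a+r$ is necessary. A separator of size $2r-2$ can be filled by $r-1$ of the pairs so as to block the last pair. Also, for $a>r+1$, the symmetric digraph of $K_{a-r-1,a}$ cannot be covered by $r$ disjoint paths. So the threshold is $(a+r)^{1+o(1)}$, uniformly in the two parameters.

\begin{corollary}\label{cor:subdivision}
Let $F$ be a digraph with $r\ge1$ arcs and no isolated vertices, with loops and parallel arcs allowed here. If $\alpha(D)\le a$ and $D$ has connectivity at least $C'(a+r)\log^{13}(a+r)$, where $C'$ is an absolute constant, then every injection $V(F)\to V(D)$ extends to a spanning subdivision of $F$ in $D$.
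\end{corollary}

To see this, choose for each arc of $F$ an out-neighbour of the image of its tail and an in-neighbour of the image of its head, all distinct and outside the image of $V(F)$. Delete that image and apply Theorem~\ref{thm:main}. Special cases are a Hamilton cycle through $r$ given vertices in a given order, and a partition into $r$ cycles each containing one given vertex. The case $r=1$ gives a near-linear bound in~\cite[Question~9]{KO}.

The proof uses a result that needs no connectivity. A \emph{path cover} is a partition of the vertex set into directed paths. Call $Z\subseteq V(D)$ an \emph{absorber} for $D$ if there are $P,Q\subseteq Z$ such that, whenever $Z\subseteq X\subseteq V(D)$, the digraph $D[X]$ has a path cover whose set of initial vertices is $P$ and whose set of terminal vertices is $Q$.

\begin{theorem}\label{thm:absorber}
Every $n$-vertex digraph $D$ with $\alpha(D)\le a$ has an absorber of size $O(a\log^7 3n)$.
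\end{theorem}

The Gallai--Milgram theorem~\cite{GM} covers each $D[X]$ by at most $a$ paths, but their ends vary with $X$. Theorem~\ref{thm:absorber} fixes the ends in advance. Some logarithmic factor is needed: an absorber is a dominating set, so a disjoint union of $a$ random tournaments requires size $\Omega(a\log(n/a))$.

Several ingredients adapt earlier ideas. Absorption with a flexible bipartite template is due to Montgomery~\cite{Montgomery}, and our choice of an expanding subgraph is in the style of Koml\'os and Szemer\'edi~\cite{KS}. Lemma~\ref{lem:core} extends the argument of Chv\'atal and Lov\'asz~\cite{CL}. The rerouting in Lemma~\ref{lem:skeleton} is related to Han's bounds on mergings of Menger paths in acyclic networks~\cite{Han}. Covering the exceptional vertices by few paths follows~\cite{AS}. Colouring at random, and then halving the number of pieces with new colours, follows~\cite{LN}. Routing by means of the cut-matching game goes back to work such as~\cite{Chuzhoy}.

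Section~3 proves Theorem~\ref{thm:absorber}. Section~4 shows that a digraph whose connectivity is critical has a skeleton of polynomial size, which removes the dependence on $n$. Section~5 combines the two.

\section{Preliminaries}

Paths and cycles are directed unless stated otherwise. Logarithms are natural and implicit constants are absolute. We write $\alpha(X)=\alpha(D[X])$. The set $N^-[X]$ consists of $X$ and its in-neighbours, and $N^+[X]$ is defined similarly. Every statement about in-neighbours has a dual, obtained by reversing all arcs. A set \emph{$t$-surrounds} a vertex if it contains at least $t$ of its in-neighbours and at least $t$ of its out-neighbours.

Besides the theorems of Menger, Tur\'an and Gallai--Milgram and the Chernoff bound, we use three known results.

\smallskip\noindent\emph{The local lemma}~\cite{AlonSpencer}. Suppose that every bad event is mutually independent of all bad events outside some family containing it, and that each of these families has total probability at most $1/4$. Then with positive probability no bad event occurs.

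\smallskip\noindent\emph{Superconcentrators}~\cite{Pippenger}. For every $N$ there is an acyclic digraph of bounded degree on $O(N)$ vertices, with $N$ inputs and $N$ outputs, in which any set of inputs is joined by disjoint paths to any equally large set of outputs. Split each other vertex into a head and a tail, joined by an edge. This gives a bounded-degree bipartite graph on $O(N)$ \emph{tail positions} and \emph{head positions}, which we call a \emph{template}. Call the inputs and outputs \emph{flexible}. The template has a perfect matching after the deletion of any equal numbers of flexible tail positions and flexible head positions.

\smallskip\noindent\emph{The cut-matching game}~\cite{KRV}. Let $n$ be even. In round $i$, one player bisects an $n$-set and the opponent chooses a perfect matching across the bisection. Let $M_i$ be the matrix that averages each matched pair. The first player can ensure that, after $g=O(\log^2n)$ rounds, all entries of $M_1\cdots M_g$ lie in $[1/(2n),3/(2n)]$.

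\smallskip
We also need two domination lemmas.

\begin{lemma}\label{lem:domination}
Let $D$ have $n$ vertices and $\alpha(D)\le a$, and let $1\le s\le a$ and $\lambda\ge1$. There is a set $K$ of $O(a(\log n+\lambda))$ vertices such that every stable $s$-set disjoint from $K$ has at least $\lambda s$ in-neighbours in $K$.
\end{lemma}

\begin{proof}
We build $K$ one vertex at a time. A stable $s$-set $I$ disjoint from the current $K$ has weight $2^{-d}$, where $d$ is its number of in-neighbours in $K$. If any such sets remain, choose $I$ at random in proportion to weight.

Some $v\notin K$ lies in $N^-[I]$ with probability at least $s/(4a)$. If not, take $j=\lfloor2a/s\rfloor+1$ independent samples $I_1,\dots,I_j$, and keep the vertices of each $I_i$ that lie in no $N^-[I_h]$ with $h\ne i$. Each vertex is kept with probability at least $1/2$. The kept vertices are distinct and form a stable set of expected size at least $js/2>a$, which is impossible.

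Adding $v$ to $K$ multiplies the total weight by at most $1-s/(8a)$. After $\lceil8a(\log n+\lambda)\rceil$ steps the total is at most $e^{-\lambda s}<2^{-\lambda s}$, as required.
\end{proof}

\begin{lemma}\label{lem:core}
Let $\alpha(D)\le a$ and $t\ge1$.

\emph{(i)} If $D$ is acyclic, then some set of at most $2at$ vertices $t$-surrounds every other vertex.

\emph{(ii)} There are sets $W\subseteq F\subseteq V(D)$ with $|W|\le2at^2$ such that $F$ $t$-surrounds every vertex outside $F$, and $W$ $t$-surrounds every vertex of $F\setminus W$. In particular, $W$ meets every nonempty set that has fewer than $t$ out-neighbours outside itself, or fewer than $t$ in-neighbours outside itself.
\end{lemma}

\begin{proof}
In an acyclic digraph, greedy selection in topological order gives a stable set containing an in-neighbour of every other vertex. Remove $t$ such sets in succession, and separately do the same in the reversed digraph. The union proves~(i).

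For~(ii), let $F_i$ be a maximal acyclic set in $D-(F_1\cup\dots\cup F_{i-1})$ for $i=1,\dots,t$, and let $F$ be their union. A vertex $v\notin F$ lies on a cycle of $D[F_i+v]$ for every $i$, so $F$ $t$-surrounds it. Obtain $W$ by applying~(i) to each $F_i$. For the last assertion, start at any vertex of the given set. We can move within the set to $F$, and then to $W$.
\end{proof}

\section{Path covers with fixed ends}

We first refine the Gallai--Milgram argument so that the initial vertices of a cover can be moved without creating new terminal vertices.

\begin{lemma}\label{lem:attach}
Let $K$ and $X$ be disjoint vertex sets such that every stable set $I\subseteq X$ has at least $|I|$ in-neighbours in $K$. Given a path cover of $D[X]$ with terminal set $Q$, there is a path cover of $D[X]$ whose terminal vertices lie in $Q$ and whose initial vertices have distinct in-neighbours in $K$.
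\end{lemma}

\begin{proof}
Choose a path cover with terminal vertices in $Q$, and a matching from $K$ to some of its initial vertices, leaving as few initial vertices unmatched as possible. Suppose that $s$ is unmatched. Regard arcs as edges of a bipartite graph between tails and heads. The arcs of the cover and of the matching then form a matching $M$.

Initially the \emph{admitted} arcs are those of $M$ and all arcs from $K$ to $X$. Some paths will be \emph{active}, each with a \emph{front} vertex. At first only the path starting at $s$ is active, and its front is $s$. We perform the following steps as long as possible.

(a) If $u\in K$ sends an arc to a front and is matched to an inactive path, activate that path, with its initial vertex as front.

(b) If $uw$ is an arc between two fronts, admit it and move the front from $u$ to the successor of $u$.

The admitted arcs inside $X$ remain acyclic. Indeed, they all point forwards if we list the vertices that have played the role of $u$ in~(b) in order of time, followed by the remaining parts of the paths.

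By induction, every front is reached as a head by an $M$-alternating path of admitted arcs from the head $s$. To check this, let $uw$ be an admitted arc entering a front. Then $u$ is the tail of an arc of $M$. Otherwise we could augment $M$, keeping all its tails and heads and creating no cycle, which would contradict our choice. So the successor needed in~(b) exists, and in both steps the alternating path extends to the new front.

When the process stops, the fronts form a stable set $I$. Every in-neighbour of $I$ in $K$ is matched to an active path other than the first. There are at most $|I|-1$ such vertices, a contradiction.
\end{proof}

A \emph{turn} at $v$ consists of distinct vertices $p_1,q_1,\dots,p_j,q_j$ other than $v$, where $j\ge1$, such that $vq_1$, $p_jv$, all $p_iq_i$ and all $p_iq_{i+1}$ with $i<j$ are arcs. Both with and without $v$, these vertices have a path cover with initial set $\{p_1,\dots,p_j\}$ and terminal set $\{q_1,\dots,q_j\}$.

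\begin{lemma}\label{lem:turn}
If $\alpha(D)\le a$, then every set of $7a$ vertices contains a vertex together with a turn at it of size $O(\log2a)$.
\end{lemma}

\begin{proof}
Form a bipartite graph on two copies $v^+,v^-$ of each given vertex, with an edge $u^+v^-$ for each arc $uv$. Repeatedly grow a ball in the remaining graph until the next sphere has at most a quarter of the size of the ball, and remove the ball and the sphere. The balls have radius $O(\log2a)$, and no edge joins two of them. The spheres contain at most $14a/5$ copies in total, so more than $4a$ vertices have both copies in balls.

Suppose that no vertex has both copies in the same ball. Colour the balls red or blue at random. The vertices $v$ with $v^+$ red and $v^-$ blue form a stable set of expected size greater than $a$, which is impossible. Hence a shortest path joining two copies of one vertex has length $O(\log2a)$. By minimality it contains no other pair of copies, so its interior is a turn.
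\end{proof}

The next lemma absorbs a part of the digraph at a proportionate cost.

\begin{lemma}\label{lem:part}
Let $D$ have $n\ge1$ vertices and $\alpha(D)\le a$, and put $\ell=\log3n$. There is a nonempty set $Y$ such that $D[Y]$ has an absorber of size $O(a\ell^6|Y|/n)$.
\end{lemma}

\begin{proof}
Every vertex set is an absorber for the digraph it induces, so we may assume $n\ge14a$. Repeated use of Lemma~\ref{lem:turn} gives a set $V'$ of $\Omega(n/\ell)$ vertices with pairwise disjoint turns of size $O(\ell)$, all outside $V'$.

Put $\eta=1/\ell$, and choose a nonempty $U_0\subseteq V'$ maximizing $|U_0|^{1-\eta}/\alpha(U_0)$. Write $m=|U_0|$ and $b=\alpha(U_0)$. Comparison with $V'$ gives $m/b\ge|V'|/(ea)$, so $b=O(a\ell m/n)$. Moreover,
\begin{equation}\label{eq:extremal}
\alpha(X)\ge b(|X|/m)^{1-\eta}\qquad\text{for all }X\subseteq U_0.
\end{equation}
It suffices to find $Y$ with $|Y|\ge m/2$ and an absorber of size $O(b\ell^5)$. We may assume $m\ge C_0b\ell^5$ for a large constant $C_0$, since otherwise $Y=U_0$ works.

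Apply Lemma~\ref{lem:domination} and its dual with $\lambda=2$, for every power of two $s\le b$. We obtain disjoint sets $K,K'\subseteq U_0$ of size $O(b\ell^2)$ such that every stable set $I$ in the rest of $U_0$ has at least $|I|$ in-neighbours in $K$ and at least $|I|$ out-neighbours in $K'$. Let $\Gamma$ be a template with $\max\{|K|,|K'|\}$ flexible positions on each side.

Apply the lemma again with $s=\lceil b/2\rceil$ and a suitable $\lambda=O(\ell^2)$. This gives two further disjoint sets $S,S'\subseteq U_0$ of \emph{spares}, of size $O(b\ell^2)$. Every stable $s$-set in the rest of $U_0$ has more than $|V(\Gamma)|$ in-neighbours in $S$ and more than $|V(\Gamma)|$ out-neighbours in $S'$.

We maintain a shrinking set $U$, initially $U_0\setminus(K\cup K'\cup S\cup S')$. Whenever some $X\subseteq U$ with $|X|\le|U|/2$ has fewer than $\eta|X|/10$ neighbours in $U\setminus X$, ignoring directions, we \emph{discard} $X$ from $U$. When there is nothing to discard, the underlying graph of $D[U]$ has diameter $O(\ell^2)$. A vertex of $K\cup S$ is \emph{live} if it has an out-neighbour in $U$, and a vertex of $K'\cup S'$ is live if it has an in-neighbour in $U$.

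Put $K$ in flexible tail positions and $K'$ in flexible head positions. Fill the other tail and head positions with live spares from $S$ and $S'$, respectively. As long as some edge of $\Gamma$ has no link, consider the vertices $x,y$ in its tail and head positions.

If one of them is not live, replace it by a new live spare from the same side. The links already built at that position become \emph{obsolete} and no longer count. If both are live, take an undirected path of length $O(\ell^2)$ in $U$ from an out-neighbour of $x$ to an in-neighbour of $y$. Declare it the \emph{link} of the edge, and remove its vertices from $U$.

Each replacement uses a new spare and affects a bounded number of edges. Thus $O(b\ell^2)$ links are built, and $O(b\ell^4)\le\eta m/20$ vertices of $U_0$ are removed other than by discarding.

\begin{claim}\label{cl:large}
At all times $|U|\ge m/2$, and a live spare is available whenever one is needed.
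\end{claim}

\begin{proof}[Proof of the claim]
Let $X$ be the union of the discarded sets. It has at most $\eta m/10$ neighbours in $U$. Suppose that $|X|$ has just exceeded $m/4$. Before this step $|U|\ge0.7m$, so now $|U|\ge0.35m$. The set $X'$ of vertices in $U$ with no neighbour in $X$ therefore satisfies
$$
|X'|\ge m/4,\qquad |X|+|X'|\ge(1-0.15\eta)m.
$$
The smaller of $|X|/m$ and $|X'|/m$ is a number $z\in[1/4,1/2]$, and $z^{1-\eta}\ge z+0.17\eta$. By~\eqref{eq:extremal}, $\alpha(X\cup X')=\alpha(X)+\alpha(X')>b$, a contradiction.

Hence $|X|\le m/4$ and $|U|\ge m/2$. Now~\eqref{eq:extremal} gives $\alpha(U)\ge b/2$, so each side has more than $|V(\Gamma)|$ live spares.
\end{proof}

Consider a link built between $x$ and $y$, and extend it by the arcs from $x$ and to $y$. Fix an arc for each of its edges, and call that arc \emph{forward} or \emph{backward} according to its direction along the path. We cover the link and the turns of its vertices in two ways. The \emph{off} state uses the backward arcs. The \emph{on} state uses the forward arcs, and also covers $x$ and $y$.

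A link vertex between a forward and a backward arc is initial in both states or terminal in both states. Any other link vertex is internal to a path in one state. In the other state it is incident with no chosen arc, and we insert it into its turn. Thus switching the link on adds $x$ to the initial set and $y$ to the terminal set, and changes these sets in no other way.

Let $Z$ consist of $K\cup K'\cup S\cup S'$, all links, and the turns of all link vertices. Then $|Z|=O(b\ell^5)$. Put $Y=Z\cup U$, using the final set $U$, and let $X\subseteq U$.

By Lemma~\ref{lem:attach} followed by its dual, $D[X]$ has a path cover whose initial vertices have distinct in-neighbours in $K$ and whose terminal vertices have distinct out-neighbours in $K'$. Extend the paths by these neighbours. They are live, so they still occupy their flexible positions. Take a perfect matching of $\Gamma$ on the other positions. Switch its links on and all other links off, including the obsolete ones. Each vertex of $K\cup K'\cup S\cup S'$ that occupies no position forms a path by itself.

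This covers $Z\cup X$. Every vertex in a tail position is initial and every vertex in a head position is terminal, so the initial and terminal sets do not depend on $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absorber}]
Apply Lemma~\ref{lem:part} repeatedly to partition $V(D)$ into sets $Y_1,Y_2,\dots$, and let $n_i$ be the number of vertices remaining when $Y_i$ is chosen. The union of their absorbers is an absorber for $D$. Since $\sum_i|Y_i|/n_i\le1+\log n$, it has size $O(a\log^7 3n)$.
\end{proof}

\section{Skeletons of critically connected digraphs}

A \emph{coil} is a path on at least two vertices whose last vertex sends an arc to its first. Suppose that $V(H)$ is partitioned into coils and single vertices, the latter called \emph{nodes}. The resulting \emph{skeleton} $J$ has the nodes and coils as its vertices. It contains all arcs of $H$ between nodes. For a node $u$ and a coil $B$, it contains $uB$ if $u$ sends an arc to the first vertex of $B$, and $Bu$ if the last vertex of $B$ sends an arc to $u$. Disjoint paths in $J$ expand to disjoint paths in $H$ that use whole coils.

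\begin{lemma}\label{lem:skeleton}
Let $H$ be $k$-connected with $\alpha(H)\le a\le k$, and let $W\subseteq V(H)$. Suppose that $H-x$ is not $k$-connected for any $x\notin W$. Then $H$ has a skeleton $J$ with $(k+|W|)^{O(1)}$ vertices and a set $T\supseteq W$ of nodes such that

\emph{(i)} $T$ $k$-surrounds every vertex of $H$;

\emph{(ii)} for all $A,B\subseteq T$ with $|A|,|B|\ge k$, there are $k$ disjoint $A$--$B$ paths in $J$.
\end{lemma}

\begin{proof}
In this proof, \emph{few} means $(k+|W|)^{O(1)}$. If $|V(H)|=k+1$, let $T=V(H)$. Assume therefore that $|V(H)|>k+1$.

A \emph{cut} is a surjection $f\colon V(H)\to\{0,1,2\}$ with exactly $k$ ones and no arc from $f^{-1}(0)$ to $f^{-1}(2)$. Every $x\notin W$ has value $1$ in some cut. If two cuts share a zero and share a two, then their pointwise minimum and maximum are cuts. Indeed, neither has an arc from $0$ to $2$, so each has at least $k$ ones, and together they have $2k$ ones.

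Let $W_0$ be the set $W$ given by Lemma~\ref{lem:core}(ii) with $t=2k+1$. The common zeros of two cuts have at most $2k$ out-neighbours outside themselves. So two cuts that share a zero share one in $W_0$, and likewise for twos. In particular, each cut has a zero and a two in $W_0$.

For $s,t\in W_0$, the cuts with $f(s)=0$ and $f(t)=2$ form a lattice. In each nonempty such lattice choose a maximal chain. If $f(x)=1$ for a member $f$ of the lattice, then $x$ also has value $1$ somewhere on the chain. Otherwise its value would jump from $0$ to $2$ between consecutive cuts $g<g'$, and $\max\{g,\min\{f,g'\}\}$ would lie strictly between them.

Divide each chain into at most $2|W_0|+1$ intervals on which the restriction to $W_0$ is constant. An interval with ends $g\le g'$ defines the \emph{band}
$$
\{x:g(x)=0,\ g'(x)=2\}.
$$
Let $T_0$ consist of $W$ and the ones of the two ends of every interval. There are few bands, and $T_0$ has few vertices.

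\begin{claim}\label{cl:bands}
Every $x\notin T_0$ lies in a band. For each band containing $x$, some cut in the lattice of that band has value $1$ at $x$. A path avoiding $T_0$ meets each band in a single subpath or not at all.
\end{claim}

\begin{proof}[Proof of the claim]
Some cut $f$ in some interval has $f(x)=1$. Since $x\notin T_0$, it lies in the band of that interval. Suppose that it also lies in the band with ends $g\le g'$. The lower ends of the two intervals share the zero $x$, and so share a zero in $W_0$. Their upper ends likewise share a two in $W_0$. These values are constant on both intervals. Hence $\max\{g,\min\{f,g'\}\}$ is a cut. It agrees with $g$ on $W_0$ and has value $1$ at $x$.

If a path avoiding $T_0$ leaves this band, its next vertex has $g=g'=0$. From then on $g'$ stays zero, so the path cannot return.
\end{proof}

Order the bands, and partition $V(H)\setminus T_0$ into \emph{cells} by assigning each vertex to the first band containing it. By Claim~\ref{cl:bands}, every path of $H$ has few maximal subpaths inside cells.

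For a cell whose band comes from the pair $s,t$, take $k$ internally disjoint $s$--$t$ paths. Each cut in the corresponding lattice has exactly one $1$ on each of these paths. Thus the paths cover the cell. Call their maximal subpaths in the cell its \emph{tracks}. There are few tracks, and they have the following property.
\begin{quote}
$(*)$ For each vertex $x$ of a cell there is a cut $h_x$ with $h_x(x)=1$ that is nondecreasing along every track of that cell and takes the value $1$ at most once on each.
\end{quote}
Consequently, every arc between nonconsecutive vertices of a track points backwards.

The vertices in odd positions on a track induce an acyclic digraph, as do those in even positions. Apply Lemma~\ref{lem:core}(i) with $t=k$ to all these sets, and add $T_0$ to the union of the resulting sets. Then add $k$ in-neighbours and $k$ out-neighbours of every vertex chosen so far. This gives a set $T$ of few vertices satisfying~(i). Remove $T$ from the cells and split the tracks accordingly. There are still few tracks, $(*)$ still holds, and every path still has few maximal subpaths inside cells.

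Call an arc inside a cell a \emph{jump} if it is not an arc of a track.

\begin{claim}\label{cl:jumps}
Suppose that a cell has $\rho$ tracks and contains $q$ disjoint paths with initial set $X$ and terminal set $Y$. Then it contains $q$ such paths using at most $2aq\rho(q+\rho)$ jumps.
\end{claim}

\begin{proof}[Proof of the claim]
Choose such a system $\mathcal Q$ with the fewest jumps. In the exchanges below we preserve all required indegrees and outdegrees, and delete any cycles that arise.

For a jump $uv$ of $\mathcal Q$, let $u'$ be the last vertex of $\mathcal Q$ strictly before $v$ on the track of $v$. If $u'$ exists and is not in $Y$, then the arc of $\mathcal Q$ leaving $u'$ is a jump, which we call the \emph{next} jump. Distinct jumps give distinct vertices $u'$ and internally disjoint track segments from $u'$ to $v$. At most $q+\rho$ jumps have no next jump. No cyclic sequence of next jumps exists, since its jumps could all be replaced by these segments. So the jumps form at most $q+\rho$ sequences. Let $u_1v_1,u_2v_2,\dots$ be one of them.

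If $i<j$ and $u_i,u_j$ lie on the same track, then $u_j$ comes first on that track. Indeed, for $h=h_{u_j}$, the equality $h(u_l)=0$ implies $h(v_l)\le1$, and then $h(u_{l+1})=0$ by~$(*)$. As $h(u_j)=1$, we cannot have $h(u_i)=0$.

If $i<j$ and $u_i,u_j$ lie on the same path of $\mathcal Q$, then $u_i$ comes first on that path. Otherwise take a counterexample with $j-i$ least. No $u_l$ with $i<l<j$ then lies between $u_j$ and $u_i$ on the path. Delete the vertices of the subpath from $v_j$ to $u_i$. For each $i\le l<j$, replace the jump $u_lv_l$ by the track segment from $u_{l+1}$ to $v_l$. This gives a system with fewer jumps.

Suppose now that $2a+1$ of the vertices $u_i$ lie on one track and on one path of $\mathcal Q$. Take every second one of them. Two of these $a+1$ vertices are adjacent. The arc between them points backwards on the track, and hence forwards on the path. It bypasses at least two jumps, contradicting minimality. Thus each sequence has at most $2aq\rho$ terms.
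\end{proof}

For all distinct $x,y\in T$ such that $xy$ is not an arc, take $k$ internally disjoint $x$--$y$ paths. In each cell, replace their maximal subpaths by the system from Claim~\ref{cl:jumps}. The result again contains $k$ internally disjoint $x$--$y$ paths. Declare as nodes the vertices of $T$, the ends of all these maximal subpaths, and the ends of all jumps used. There are few nodes. What remains of the tracks is a collection of few segments. Each of our paths traverses a segment completely or avoids it.

It remains to divide each segment into coils separated by nodes. Let $z$ be its first unprocessed vertex. If no later vertex of the segment sends an arc to $z$, make $z$ a node. Otherwise let $z'$ be the last vertex that does. Make the subpath from $z$ to $z'$ a coil, and make the following vertex of the segment, if there is one, a node.

There are no backward arcs between the successive vertices $z$, so every second one of them gives a stable set. Each segment therefore needs at most $2a$ steps. The skeleton $J$ has few vertices, and all the $x$--$y$ paths above are expansions of paths in $J$. Menger's theorem now gives~(ii).
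\end{proof}

We next divide a skeleton into several well-connected parts. A path has colour $c$ if all its vertices do.

\begin{lemma}\label{lem:colour}
Let $J$ and $T$ be as in Lemma~\ref{lem:skeleton}, and put $N=|V(J)|$. Let $\mathcal A$ be a family of at most $2k$ subsets of $T$, each of size at least $k$. If $k\ge C_1m^3a\log^2N$ for a large constant $C_1$, then $V(J)$ has an $m$-colouring with the following property. For every colour $c$ and all $A,B\in\mathcal A$, no set of fewer than $k/(2m^3)$ vertices meets every $A$--$B$ path of colour $c$.
\end{lemma}

\begin{proof}
Colour the vertices independently and uniformly. For each pair $A,B$, fix $k$ disjoint $A$--$B$ paths in $J$. For any sets $X_0,Y_0$ of $O(a\log N)$ nodes, let
$$
X'=A\cup N^+[X_0],\qquad Y'=B\cup N^-[Y_0],
$$
where neighbourhoods are taken among the nodes. From each of the $k$ paths choose an \emph{obstacle} as follows. If the path has a node in both or neither of $X',Y'$, take that node. Otherwise it has two successive nodes, the first in $X'$ and the second in $Y'$. Take these together with the coil between them, if there is one.

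The obstacles are disjoint and have at most three vertices each. By the Chernoff bound, fewer than $k/(2m^3)$ of them have a given colour with probability at most $e^{-k/(8m^3)}$. There are $e^{O(a\log^2N)}$ choices of $A,B,X_0,Y_0$ and the colour. Fix a colouring for which none of these events occurs.

Suppose that $S$ meets all $A$--$B$ paths of colour $c$. Let $X$ be the set of nodes reached from $A$ by paths of colour $c$ avoiding $S$. Let $Y$ consist of the other nodes of colour $c$ outside $S$. Lemma~\ref{lem:domination} with $s=\lambda=1$, and its dual, give sets $X_0\subseteq X$ and $Y_0\subseteq Y$ of size $O(a\log N)$ with $X\subseteq N^+[X_0]$ and $Y\subseteq N^-[Y_0]$. Among the nodes of colour $c$ outside $S$, those in $X'$ are exactly $X$, and those in $Y'$ are exactly $Y$. Hence every obstacle of colour $c$ meets $S$, and $|S|\ge k/(2m^3)$.
\end{proof}

\section{Proof of the near-linear bound}

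A \emph{switch} consists of four distinct vertices $p,p',q,q'$ with all four arcs from $\{p,p'\}$ to $\{q,q'\}$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Delete the $2r$ prescribed vertices and call the remaining digraph $D'$. If $C$ is large enough, we can fix an integer $k$ such that $D'$ is $k$-connected, $V(D')$ $k$-surrounds every prescribed vertex, and
\begin{equation}\label{eq:k}
k\ge C_2(a+r)\log^{13}k,
\end{equation}
where $C_2$ is as large a constant as we wish.

Apply Lemma~\ref{lem:core}(ii) to $D'$ with $t=2k$, obtaining $W$ and $F$. Add to $W$ a set of $k$ in-neighbours and $k$ out-neighbours in $D'$ of each prescribed vertex. Let $L\supseteq W$ be a minimal set for which $D'[L]$ is $k$-connected.

By Gallai--Milgram, cover $V(D')\setminus(L\cup F)$ by at most $a$ paths. An initial vertex with fewer than $k$ in-neighbours in $L$ has more than $k\ge2a$ in-neighbours in $F\setminus L$. The dual statement holds for terminal vertices. Extend the paths at all such ends by distinct vertices of $F\setminus L$, and cover the rest of $F\setminus L$ by at most $a$ further paths.

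These \emph{outer paths} cover $V(D')\setminus L$. Since $L$ $2k$-surrounds every vertex of $F\setminus L$, each initial vertex now has $k$ in-neighbours in $L$ and each terminal vertex has $k$ out-neighbours in $L$. Add these neighbours to $W$. Lemma~\ref{lem:skeleton}, applied to $D'[L]$, gives a skeleton $J$ with $N=k^{O(1)}$ vertices and a set $T\supseteq W$.

\begin{claim}\label{cl:cover}
There are a set of $O(a\log^7k)$ \emph{reserved} vertices of $J$ and sets $P,Q\subseteq V(D')$ of size $O(a\log^7k)$ with the following properties. Each vertex of $P$ has $k$ in-neighbours in $T$, and each vertex of $Q$ has $k$ out-neighbours in $T$. For every union $E$ of unreserved nodes and coils, $D'-E$ has a path cover with initial set $P$ and terminal set $Q$.
\end{claim}

\begin{proof}[Proof of the claim]
Call a coil \emph{long} if it has more than $2N^2$ vertices. Its first $2N^2$ vertices form its \emph{prefix}, and the remaining path is its \emph{body}. The \emph{pool} consists of all vertices of $L$ outside the bodies. It has $k^{O(1)}$ vertices, so Theorem~\ref{thm:absorber} gives it an absorber $Z_1$ of size $O(a\log^7k)$. A long coil is \emph{broken} if it meets $Z_1$, and \emph{intact} otherwise.

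Choose a representative $v_B$ in the prefix of each intact coil $B$, independently and uniformly. For distinct intact coils $B,B'$, the probability that $v_B$ is the first in-neighbour of $v_{B'}$ on $B$ is at most $1/(2N^2)$. So we can fix the representatives such that, whenever $v_Bv_{B'}$ is an arc, some vertex before $v_B$ on $B$ also sends an arc to $v_{B'}$.

Any path of representatives now lifts to a path through the bodies of their coils. Enter $B$ at $v_B$ and follow it to its last vertex. If another coil $B'$ comes next, return to the first vertex of $B$, continue to an in-neighbour of $v_{B'}$ preceding $v_B$, and move to $v_{B'}$. The lift begins at the first representative and ends at the last vertex of the last coil. In these coils it misses only pool vertices.

Let $Z_2$ be an absorber of size $O(a\log^7k)$ for the digraph induced by the representatives. Reserve every node and coil meeting $Z_1\cup Z_2$. Given $E$, take the outer paths and the bodies of the broken coils. Next use $Z_2$ to cover the representatives outside $E$, and lift this cover. The vertices of $D'-E$ still uncovered lie in the pool and include $Z_1$, so we can cover them using $Z_1$. The initial and terminal sets are independent of $E$. The neighbour conditions follow from Lemma~\ref{lem:skeleton}(i) and the choice of $W$.
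\end{proof}

Put $P^*=P\cup\{y_r\}$ and $Q^*=Q\cup\{x_r\}$. Let $R$ be a sufficiently large constant multiple of $(a+r)\log^7k$.

We choose $R$ disjoint switches on unreserved vertices of $T$. They can be found greedily. After at most $k/2$ vertices are deleted from $T$, the remaining digraph has some order $n'$ and average indegree $d\ge k/2$. Tur\'an's theorem gives $n'\le a(2d+1)<d(d-1)$. Hence $\sum_v\binom{d^-(v)}2>\binom{n'}2$, and some two vertices have two common out-neighbours.

The \emph{out-ports} are the vertices of $Q^*$, the vertices $x_i$, and the heads $q,q'$ of the switches. The \emph{in-ports} are the vertices of $P^*$, the vertices $y_i$, and the tails $p,p'$ of the switches. Let $\mathcal A$ consist of the out-neighbourhoods in $T$ of the out-ports and the in-neighbourhoods in $T$ of the in-ports. Apply Lemma~\ref{lem:colour} with $m$ a sufficiently large constant multiple of $\log^2k$. By~\eqref{eq:k}, its hypotheses hold and $k/(2m^3)>10R$. Menger's theorem gives the following.
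\begin{quote}
$(**)$ Take any colour, a list of $j\le R$ out-ports and a list of $j$ in-ports, with repetitions allowed. The two lists can be joined, in some order, by $j$ paths whose interiors are disjoint expansions of paths of that colour, avoiding all reserved vertices and all switches.
\end{quote}
Indeed, treat the list entries as distinct new vertices. A separator of size less than $j$ misses an entry of each list. Together with the reserved vertices and the switches it contains fewer than $10R$ vertices of $J$, so it leaves a path between these two entries.

We grow paths, called \emph{wires}, from out-ports. In one \emph{round} we choose two disjoint families of wires of the same size, and that many unused switches. Using $(**)$ with two new colours, we extend the first family to the tails $p$ and the second to the tails $p'$. We then extend the wires along the arcs $pq$ and $p'q'$. Thus we choose the two families, but do not control which wires meet at a switch.

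\begin{claim}\label{cl:link}
Using $O(\log^2k)$ colours and $O(r\log^4k)$ switches, we can find disjoint paths $P_1,\dots,P_{r-1}$, with $P_i$ from $x_i$ to $y_i$, whose interiors are unions of unreserved nodes and coils.
\end{claim}

\begin{proof}[Proof of the claim]
Assume $r\ge2$. Let $\lambda$ be an even integer that is a large constant multiple of $\log^2k$, and put $n=\lambda(r-1)$. Start $\lambda$ wires at each $x_i$ with $i<r$. Play the cut-matching game twice in succession on these $n$ wires, with the meetings at switches as the opponent's matchings. This takes $g=O(\log^2k)$ rounds in all. Since $n\le k$, the constant here does not depend on $\lambda$. With one further colour, end $\lambda$ wires at each $y_i$ with $i<r$.

The switch arcs cut the interior of each wire into $g+1$ segments, and all these segments are disjoint. For each $i$, start on a uniformly random wire at $x_i$. At every switch, change to the other wire with probability $1/2$. This traces a path in $D$. Let $P_i$ be this path conditioned on ending at $y_i$, chosen independently for different $i$.

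Before conditioning, the probabilities of using a given segment sum over $i$ to $1/\lambda$, because the transition matrices are doubly stochastic. From any segment up to the end of the first game, the probability of ending at $y_i$ lies in $[\lambda/(2n),3\lambda/(2n)]$, by the second game. So conditioning multiplies the probability of using such a segment by at most $3$. Reversing time gives the same bound for the later segments. Thus every segment is used by at most $3/\lambda$ of the paths in expectation.

For fixed $i$, the probabilities that $P_i$ meets $P_j$ therefore sum over $j\ne i$ to at most $3(g+1)/\lambda\le1/8$. Each such event depends only on $P_i$ and $P_j$. The local lemma gives a choice in which the paths are disjoint.
\end{proof}

Finally, start one wire at each vertex of $Q^*$, using new colours and switches. Keep an auxiliary forest on these wires, initially with no edges. In each round, split the components of the forest into two equal groups, leaving one out if necessary. Take one wire from each component in the two groups to form the two families. Join two wires in the forest when they meet at a switch.

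After $\lceil\log_2|Q^*|\rceil$ rounds the forest is a tree, and $|Q^*|-1$ switches have been used. With a last colour, end the wires at the vertices of $P^*$. The total numbers of colours and switches used are at most $m$ and $R$.

Let $E$ be the union of the interiors of these wires and of $P_1,\dots,P_{r-1}$. Take the path cover of $D'-E$ from Claim~\ref{cl:cover}, and add an artificial arc $y_rx_r$. Together with the wires, this gives disjoint cycles covering every vertex outside $P_1,\dots,P_{r-1}$. Each cycle contains a wire.

Consider the switches of the tree one at a time. If $pq$ and $p'q'$ lie on different cycles, replace them by $pq'$ and $p'q$. This merges the two cycles and does not affect the other switches. Cycles are never split, so at the end the vertices of any two wires adjacent in the tree lie on the same cycle. Hence there is only one cycle. Deleting the artificial arc leaves the required path $P_r$.
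\end{proof}

In~\eqref{eq:k}, seven logarithmic factors come from Theorem~\ref{thm:absorber} and six from the colouring. We have not optimized them. For symmetric digraphs, and for nonspanning linkages in tournaments, the linear bounds of~\cite{AS} and~\cite{Pokrovskiy} are stronger. Our argument does not show that connectivity $O(a+r)$ suffices in Theorem~\ref{thm:main}, and it does not settle the conjecture of Jackson and Ordaz.

\end{document}
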